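\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Af}{\mathfrak{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
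\newcommand{\uo}{{\underline{\omega}}}

\title[Exponential mixing with arbitrary noise]{Exponential mixing for random dynamical systems and the Pierrehumbert model with arbitrary noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, at every amplitude, which nonconstant laws of IID phases make Pierrehumbert's alternating shear flow an almost-sure exponential mixer. All of them do, apart from an explicit family of two-point laws, which is empty at amplitudes below $\pi$. When the two phases in a period may be dependent, we prove exponential mixing for every law with infinite support, and for every nonconstant law if the amplitude is small. This settles the problem of a single shared phase posed by Blumenthal, Coti Zelati and Gvalani. The proofs rest on a criterion for a spectral gap of the two-point motion of random volume-preserving $C^1$ diffeomorphisms. It involves only the support of the noise, and on surfaces it is necessary as well as sufficient.
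\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Stirring a fluid draws a passive scalar into thin filaments, until it looks uniform at any fixed scale. The standard model of this process is the transport equation
\begin{equation}\label{eq:transport}
\partial_t\rho+u\cdot\nabla\rho=0
\end{equation}
on $\T^2$, $\T=\R/2\pi\Z$, with $u$ divergence-free and $\rho$ mean-free. Its progress is measured by the decay of the norms $\|\rho(t)\|_{H^{-s}}$, $s>0$, which is at best exponential when $u$ is uniformly Lipschitz.

Blumenthal, Coti Zelati and Gvalani \cite{BCG} proved that exponential decay is attained, for all regular data at once, by almost every realization of a random flow due to Pierrehumbert \cite{P}. Their proof uses two independent, uniformly distributed phases per period to steer pairs of particles, and they asked whether less randomness would do. We show that almost any randomness does. This paper contains:
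\begin{itemize}
\item[(a)] a criterion for exponential mixing on compact manifolds which needs no density, controllability or Lyapunov exponent (Sections \ref{sec:prelim} and \ref{sec:mixing}); and
\item[(b)] its application to the Pierrehumbert model, with a complete classification for IID phases (Section \ref{sec:iid}) and results for dependent phases (Section \ref{sec:joint}).
\end{itemize}

\subsection{The Pierrehumbert model}
Fix an amplitude $\tau>0$. Let $\uo=(\omega_1,\omega_2,\dots)$ be IID with an arbitrary law $\mu$ on $\T^2$, and write $\omega_n=(\omega_n^1,\omega_n^2)$. During the $n$-th period, $u$ equals $(\sin(x_2-\omega_n^1),0)$ for a time $\tau$ and then $(0,\sin(x_1-\omega_n^2))$ for a time $\tau$. With
\[
f^H_\beta(x)=(x_1+\tau\sin(x_2-\beta),\,x_2),\qquad f^V_\beta(x)=(x_1,\,x_2+\tau\sin(x_1-\beta)),
\]
the flow map at time $2n\tau$ is $f^n_\uo=f_{\omega_n}\circ\dots\circ f_{\omega_1}$, where $f_\omega=f^V_{\omega^2}\circ f^H_{\omega^1}$.

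We call the model \emph{exponentially mixing} if for all $q,s>0$ there are $\alpha>0$ and a random variable $D\ge1$ with $\E D^q<\infty$ such that, almost surely,
\begin{equation}\label{eq:EM}
\Big|\int\varphi\;\psi\circ f^n_\uo\,\dd x\Big|\le D\,\ee^{-\alpha n}\|\varphi\|_{H^s}\|\psi\|_{H^s}
\end{equation}
for all $n$ and all mean-free $\varphi,\psi\in H^s$. The main theorem of \cite{BCG} is this property for uniform $\mu$.

We also consider a stronger property. Let $L^2_0$ be the space of complex mean-free $L^2$ functions, with volume normalized to one. The two-point operator $P^{(2)}\Phi(x,y)=\E\,\Phi(f_\omega x,f_\omega y)$ acts on $L^2_0\otimes L^2_0$, and we define its \emph{gap} by
\begin{equation}\label{eq:gap}
\gamma=1-\sup_{\|\Phi\|_{L^2}=1}|\langle P^{(2)}\Phi,\Phi\rangle|.
\end{equation}
Section \ref{sec:prelim} shows that $\gamma>0$ if and only if $P^{(2)}$ has spectral radius less than one. In that case the model is exponentially mixing, with $\alpha=s\gamma/(2q(2+s))$ for $q\geq2$.

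Suppose first that all the phases are independent, with a common law $m$ on $\T$. We say that $(\tau,m)$ is \emph{resonant} if $\Supp m$ consists of two distinct points $c\pm\theta$ and $\tau\sin\theta\in\pi\Z$. A resonant pair is \emph{exceptional} if
\[
\cos\theta=0,\qquad\text{or}\qquad \tau\sin\theta\in2\pi\Z\ \text{ and }\ |\tau\cos\theta|\le2.
\]

\begin{thm}\label{thm:iid}
Let $\tau>0$ and $\mu=m\otimes m$, where $m$ is not a point mass.
\begin{itemize}
\item[(a)] The model is exponentially mixing if and only if $(\tau,m)$ is not exceptional. In the exceptional case, \eqref{eq:EM} fails for every sequence of phases in $\Supp m$ and all $D,\alpha,s>0$.
\item[(b)] We have $\gamma>0$ if and only if $(\tau,m)$ is not resonant.
\end{itemize}
\end{thm}

Thus three possible phases suffice at every amplitude. Two suffice whenever $\tau<\pi$, however close together they are and however biased the choice between them. The threshold $\pi$ is sharp, since the phases $\{0,\pi\}$ are exceptional at $\tau=\pi$.

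\begin{thm}\label{thm:joint}
Let $\mu$ be any probability measure on $\T^2$.
\begin{itemize}
\item[(a)] If $\Supp\mu$ is infinite, then $\gamma>0$ for every $\tau>0$.
\item[(b)] For each $\tau\notin\pi\Z$ there are $c,\delta>0$, independent of $\mu$, such that
\[
\gamma\ge c\iint_{|\omega-\omega'|\le\delta}|\omega-\omega'|^2\,\dd\mu(\omega)\,\dd\mu(\omega').
\]
\item[(c)] There is an absolute constant $\tau_0>0$ such that, for $\tau\le\tau_0$, the following are equivalent: $\gamma>0$; the model is exponentially mixing; $\mu$ is not a point mass.
\end{itemize}
\end{thm}

Part (a), applied to the uniform law on the diagonal, solves the problem of one-dimensional phases posed in \cite[Remark 1.2]{BCG}. Part (b) says that small noise of any kind produces mixing at a rate at least proportional to its variance.

\begin{cor}\label{cor:diff}
Suppose $\gamma>0$ and let $q,s>0$. There are $\alpha>0$ and random variables $D_\kappa$, with $\sup_{\kappa\ge0}\E D_\kappa^q<\infty$, such that all mean-free solutions of $\partial_t\rho+u\cdot\nabla\rho=\kappa\Delta\rho$ satisfy
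\[
\|\rho(2n\tau)\|_{H^{-s}}\le D_\kappa\ee^{-\alpha n}\|\rho(0)\|_{H^s}.
\]
\end{cor}

\begin{rmk}
We do not classify all joint laws. For $\tau>\tau_0$ we leave open the finitely supported laws not covered by Theorem \ref{thm:iid} or Theorem \ref{thm:joint}(b). This includes the deterministic model. For that model, Theorem \ref{thm:iid}(a) applied to a constant sequence does rule out exponential mixing whenever $4\pi^2j^2\le\tau^2\le4\pi^2j^2+4$ for an integer $j\geq1$.
\end{rmk}

\subsection{A general dynamical system framework}
Let $M$ be a compact Riemannian manifold without boundary, of dimension $d\ge2$. Let $\Dc$ be the group of its volume-preserving $C^1$ diffeomorphisms, with the $C^1$ topology. Each $g\in\Dc$ acts on $L^2(M)$ by $U_g\varphi=\varphi\circ g^{-1}$. It also acts on the bundle $\widehat M$ of tangent hyperplanes by $(x,E)\mapsto(g(x),D_xg\,E)$; for a surface, this is the projective dynamics. We consider two conditions on a set $S\subset\Dc$.
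\begin{itemize}
\item[(NI)] No probability measure on $\widehat M$ is invariant under every $g\in S$.
\item[(WM)] No nonzero finite-dimensional subspace of $L^2_0(M)$ is invariant under every $U_g$, $g\in S$.
\end{itemize}
Neither condition changes if $S$ is replaced by the closed group it generates. Exponential mixing and the gap $\gamma(\mu)$ are defined as above for IID compositions with any law $\mu$ on $\Dc$. We identify a law of phases with the law of $f_\omega$.

\begin{thm}\label{thm:general}
Let $\mu$ be a Borel probability measure on $\Dc$.
\begin{itemize}
\item[(a)] If $\Supp\mu$ satisfies {\rm(NI)} and {\rm(WM)}, then $\gamma$ is bounded below by a positive constant on a weak neighborhood of $\mu$. In particular, $\mu$ is exponentially mixing.
\item[(b)] If $d=2$, $\Supp\mu$ is compact and $\gamma(\mu)>0$, then $\Supp\mu$ satisfies {\rm(NI)} and {\rm(WM)}.
\end{itemize}
\end{thm}

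\subsection{Discussion}
The reduction of almost-sure mixing to the two-point motion appears in \cite{DKK} and is central to \cite{BCG}. For uniform phases, Cooperman, Iyer and Son \cite{CIS} obtained mixing uniformly in the diffusivity, and Son \cite{Son} obtained an explicit rate. Blumenthal and Cooperman \cite{BC} proved a rate of order $\log\tau$ at large amplitude, for IID phases with a bounded density. Random switching times are treated in \cite{Coop,Zhang}. All these works use absolutely continuous noise.

The closest results for singular noise are due to DeWitt and Dolgopyat. They proved that expansion on average implies exponential mixing on surfaces \cite{DD1}, and that coexpansion on average gives an essential spectral gap in any dimension \cite{DD2}; see also \cite{DDZ} for ergodicity. In \cite{DD2} they verify coexpansion for the original Pierrehumbert model, and their stability theorem extends mixing to nearby laws. Their essential gap on $L^2$ assumes coexpansion for both the system and its inverse, which implies (NI). To verify expansion one must control all stationary measures, whereas (NI) concerns only invariant ones. This difference is what lets us handle arbitrary phases. Moreover, the resonant mixers of Theorem \ref{thm:iid} are not expanding on average, since they have a tangent vector that is contracted by every realization.

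Several of our tools are borrowed. Almost invariant Hilbert--Schmidt operators and invariant states come from Bekka's theory of amenable representations \cite{Bekka}; see \cite{BG} for the link with random walks. For toral automorphisms, passing from almost invariant vectors to an invariant measure on projective space is classical \cite{Burger}. We use the defect measures of G\'erard and Tartar \cite{Gerard,Tartar} to do this for nonlinear maps. The use of twist maps to confine invariant measures to finite orbits is inspired by Cantat and Dujardin \cite{CD}, and Lemma \ref{lem:drift} constructs a drift function in the manner of \cite{EM}.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} relates the gap to almost-sure mixing. Section \ref{sec:mixing} proves Theorem \ref{thm:general} and Corollary \ref{cor:diff}. Sections \ref{sec:iid} and \ref{sec:joint} prove Theorems \ref{thm:iid} and \ref{thm:joint}. Two auxiliary lemmas are proved in the appendices.

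\section{Two-point operators and random dynamical systems}\label{sec:prelim}

\subsection{The two-point gap}
We write $\|\cdot\|_2$ and $\|\cdot\|_1$ for the Hilbert--Schmidt and trace norms. Identify $L^2_0\otimes L^2_0$ with the Hilbert--Schmidt operators on $L^2_0$, extended by zero on constants. The adjoint of $P^{(2)}$ is then $\Pc T=\E\,U_fTU_f^*$, where $f$ has law $\mu$. Expanding the square gives
\begin{equation}\label{eq:var}
\gamma(\mu)=\tfrac12\inf\big\{\E\|U_fTU_f^*-zT\|_2^2:\ \|T\|_2=1,\ |z|=1\big\}.
\end{equation}
In particular, $\gamma$ is concave in $\mu$.

For an operator $A$ on a complex Hilbert space, let $w(A)=\sup_{\|v\|=1}|\langle Av,v\rangle|$. Berger's power inequality \cite{Pearcy} states that $w(A^n)\le w(A)^n$, and so
\begin{equation}\label{eq:berger}
\|A^n\|\le2w(A)^n.
\end{equation}
Hence $\|\Pc^n\|\le2\ee^{-\gamma n}$. If $\gamma=0$, then \eqref{eq:var} provides an approximate eigenvalue of modulus one. So $\gamma>0$ exactly when $\Pc$ has spectral radius less than one. Testing on rank-one operators, we obtain
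\begin{equation}\label{eq:ms}
\E|\langle U_{f^n_\uo}\varphi,\psi\rangle|^2\le2\ee^{-\gamma n}\|\varphi\|_{L^2}^2\|\psi\|_{L^2}^2,\qquad\varphi,\psi\in L^2_0.
\end{equation}

\subsection{Deducing scalar mixing}
Let $(e_k)$ be an orthonormal basis of $L^2_0$ with $-\Delta e_k=\lambda_ke_k$, and define the $H^s$ norm by the weights $(1+\lambda_k)^{s/2}$. On $\T^2$ we use the Fourier basis.

\begin{lem}\label{lem:as}
Let $\mathcal U_n$ be random contractions of $L^2_0$ with $\E|\langle\mathcal U_ne_k,e_l\rangle|^2\le C_0\ee^{-\eta n}$ for all $k,l,n$, where $\eta>0$. Let $q\ge2$, $s>0$ and $\alpha=s\eta/(2q(d+s))$. Then
\[
\E\Big(\sup_n\ee^{\alpha n}\|\mathcal U_n\|_{H^s\to H^{-s}}\Big)^q\le C(M,C_0,\eta,q,s).
\]
\end{lem}

\begin{proof}
Put $X_n=\|\mathcal U_n\|_{H^s\to H^{-s}}\le1$. The projection $\Pi$ onto the modes with $1+\lambda_k\le R^2$ has rank $O(R^d)$, and $X_n\le\|\Pi\mathcal U_n\Pi\|_2+2R^{-s}$. Taking $R=\ee^{\eta n/(2d+2s)}$, we get
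\[
\E X_n^q\le\E X_n^2\lesssim R^{2d}\ee^{-\eta n}+R^{-2s}=2\ee^{-2q\alpha n}.
\]
Multiply by $\ee^{q\alpha n}$ and sum over $n$.
\end{proof}

By \eqref{eq:ms}, a positive gap therefore implies exponential mixing.

\subsection{A necessary condition for mixing}

\begin{lem}\label{lem:stretch}
Let $f_1,f_2,\dots$ lie in a compact subset of $\Dc$, and suppose that $f^n=f_n\circ\dots\circ f_1$ satisfies \eqref{eq:EM} for some constants $D,\alpha,s>0$. Then for all $\ell\ge1$ and $x\in M$,
\[
\liminf_{n\to\infty}\frac1{n\ell}\sum_{i=0}^{n-1}\log\big|D_{f^{i\ell}(x)}(f_{i\ell+\ell}\circ\dots\circ f_{i\ell+1})\big|\ge\eps:=\frac{\alpha}{4(d+s)}.
\]
\end{lem}

\begin{proof}
Suppose the average is below $\eps$ for infinitely many $n$. Its terms are nonnegative, by volume preservation. By compactness there is a small $r>0$ such that every $\ell$-fold block $h$ has Lipschitz constant at most $\ee^{\eps\ell}|D_yh|$ on every ball $B(y,r)$. By induction over the blocks, $f^{n\ell}$ maps $B(x,r_n)$ into $B(f^{n\ell}(x),r)$ for these $n$, where $r_n=r\ee^{-2\eps n\ell}$.

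Let $\psi$ be mean-free and equal to one on the second ball, with $\|\psi\|_{H^s}\lesssim1$. Let $\varphi$ be a bump function adapted to the first ball, minus its mean. The left side of \eqref{eq:EM} is $\gtrsim r_n^d$, while $\|\varphi\|_{H^s}\lesssim r_n^{-s}$. Hence $\ee^{-\alpha n\ell/2}\lesssim\ee^{-\alpha n\ell}$, a contradiction.
\end{proof}

\section{Almost-sure mixing for incompressible RDS with arbitrary noise}\label{sec:mixing}

If the gap vanishes, then \eqref{eq:var} gives almost invariant operators. Their mass either stays partly at bounded frequencies, which violates (WM), or escapes to infinity along a distribution of directions, which violates (NI). We now make this precise.

\subsection{Defect measures}
Let $\Af$ be the norm closure of the classical pseudodifferential operators of order zero on $L^2(M)$. It is a separable unital $C^*$-algebra containing the compact operators, and the principal symbol identifies its quotient by the compact operators with $C(S^*M)$ \cite{Seeley}. Here $S^*M$ is the cosphere bundle. A diffeomorphism $g$ acts on it by a map $\tilde g$ induced by $\xi\mapsto(D_xg)^{-T}\xi$. The projection $S^*M\to\widehat M$, $\xi\mapsto\ker\xi$, is equivariant.

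\begin{lem}\label{lem:egorov}
Let $A\in\Af$ have symbol $a$. For $g\in\Dc$, the operator $U_g^*AU_g$ belongs to $\Af$ and has symbol $a\circ\tilde g$. It depends on $g$ continuously in operator norm.
\end{lem}

The proof is in Appendix \ref{app:egorov}. For an operator $T$ on $L^2(M)$ with $\|T\|_2=1$, put
\[
\Ec_T(g)=\|U_gTT^*U_g^*-TT^*\|_1 .
\]
The triangle inequality and the bound $\|AB\|_1\le\|A\|_2\|B\|_2$ give, for $|z|=1$,
\begin{equation}\label{eq:E}
\Ec_T(g\circ h^{\pm1})\le\Ec_T(g)+\Ec_T(h),\qquad\Ec_T(g)\le2\|U_gTU_g^*-zT\|_2 .
\end{equation}
Let $\nu_T$ be the absolutely continuous probability measure on $M$ defined by $\int\chi\,\dd\nu_T=\tr(TT^*\chi)$, where $\chi\in L^\infty$ acts by multiplication.

\begin{prop}\label{prop:limit}
Suppose that $\|T_k\|_2=1$ and $\|T_k^*1\|_{L^2}\to0$. After passing to a subsequence, there is a closed subgroup $\Gamma\subset\Dc$ with the following properties.
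\begin{itemize}
\item[(i)] If $g_k\to g$ in $\Dc$ and $\Ec_{T_k}(g_k)\to0$, then $g\in\Gamma$.
\item[(ii)] If $\Gamma$ satisfies {\rm(WM)}, then it preserves a probability measure on $\widehat M$ whose projection to $M$ is the weak limit of $\nu_{T_k}$.
\end{itemize}
In particular, $\Gamma$ does not satisfy both {\rm(NI)} and {\rm(WM)}.
\end{prop}

\begin{proof}
Since $\Af$ is separable, we may assume that $\tr(T_kT_k^*A)\to\Lambda(A)$ for all $A\in\Af$, where $\Lambda$ is a positive functional with $\Lambda(\Id)=1$. Let $\Gamma$ consist of those $g$ with $\Lambda(U_g^*AU_g)=\Lambda(A)$ for all $A\in\Af$. By Lemma \ref{lem:egorov} it is a closed subgroup. The same lemma gives (i), because
\[
\big|\tr\big(T_kT_k^*(U_{g_k}^*AU_{g_k}-A)\big)\big|\le\Ec_{T_k}(g_k)\|A\|.
\]

On compact operators, $\Lambda(A)=\tr(RA)$ for a trace-class operator $R\ge0$. This operator commutes with $U_g$ for $g\in\Gamma$, and $\langle R1,1\rangle=\lim\|T_k^*1\|^2=0$. If $R\ne0$, its top eigenspace is a finite-dimensional invariant subspace of $L^2_0$. Under (WM), therefore, $\Lambda$ vanishes on compact operators, and it is given by integrating the symbol against a probability measure on $S^*M$. This measure is $\Gamma$-invariant by Lemma \ref{lem:egorov}. Push it forward to $\widehat M$, and take $A=\chi\in C(M)$ to identify its projection to $M$.
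\end{proof}

\subsection{Sufficiency and necessity}

\begin{proof}[Proof of Theorem \ref{thm:general}(a)]
Suppose that $\mu_k\to\mu$ weakly and $\gamma(\mu_k)\to0$. By Skorokhod's representation theorem, there are random maps $f_k,f$ with these laws such that $f_k\to f$ almost surely. By \eqref{eq:var} and \eqref{eq:E}, there are $T_k$ with $\|T_k\|_2=1$, $T_k^*1=0$ and $\E\,\Ec_{T_k}(f_k)^2\to0$. Along a subsequence, $\Ec_{T_k}(f_k)\to0$ almost surely. The group $\Gamma$ of Proposition \ref{prop:limit} then contains $f$ almost surely, and so it contains $\Supp\mu$. It thus satisfies (NI) and (WM), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(b)]
The orthogonal projection onto a finite-dimensional invariant subspace is fixed by $\Pc$, so $\gamma(\mu)>0$ implies (WM).

Suppose (NI) fails, and let $\sigma$ be an extreme point of the set of invariant probability measures on $\widehat M$. Replace $\mu$ by the average of the laws of $f$ and $f^{-1}$. This replaces $\Pc$ by $(\Pc+\Pc^*)/2$, so the gap stays positive and the new system is exponentially mixing. By Lemma \ref{lem:stretch}, Fatou's lemma and the invariance of $\sigma$, there is $\eps>0$ such that
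\begin{equation}\label{eq:pos}
\frac1\ell\,\E\int\log|D_xf^\ell_\uo|\,\dd\sigma\ge\eps\qquad\text{for all }\ell\ge1.
\end{equation}

On the other hand, $g\mapsto\int\log\big|D_xg|_E\big|\,\dd\sigma(x,E)$ is a homomorphism on the group preserving $\sigma$, so its mean under the symmetric law is zero. Since $\sigma$ is ergodic, the random ergodic theorem gives $\log\big|D_xf^\ell_\uo|_E\big|=o(\ell)$ almost everywhere. In orthonormal frames adapted to $E$ and its images, the one-step derivatives are bounded triangular matrices of determinant $\pm1$. The products of their diagonal entries, and the reciprocals of these products, are $\ee^{o(\ell)}$. Summing for the off-diagonal entry gives $\log|D_xf^\ell_\uo|=o(\ell)$. By bounded convergence, this contradicts \eqref{eq:pos}.
\end{proof}

\subsection{Uniformity in the diffusivity}

\begin{proof}[Proof of Corollary \ref{cor:diff}]
Let $W_t$ be an independent Brownian motion. The flow map of $\dd X=u\,\dd t+\sqrt{2\kappa}\,\dd W_t$ over one period belongs to $\Dc$, and it converges almost surely to $f_\omega$ as $\kappa\to0$. By both parts of Theorem \ref{thm:general}, the gap of its law is bounded below uniformly for $\kappa\le\kappa_0$, for some $\kappa_0>0$. The solution operator $\mathcal U_n$ at time $2n\tau$ is the Brownian average of $U_{X_{2n\tau}}$. By \eqref{eq:ms} and Jensen's inequality, it satisfies the hypothesis of Lemma \ref{lem:as} with constants independent of $\kappa\le\kappa_0$. For $\kappa\geq\kappa_0$, the energy estimate gives $\|\mathcal U_n\|_{L^2_0\to L^2_0}\le\ee^{-2\kappa_0\tau n}$, which suffices.
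\end{proof}

\section{Application to Pierrehumbert: independent phases}\label{sec:iid}

\subsubsection*{Notation}
Define $g_\beta(x)=(x_2,\,x_1+\tau\sin(x_2-\beta))$. Then $f_\omega=g_{\omega^2}\circ g_{\omega^1}$, so we may study IID compositions of the maps $g_\beta$, with $\beta$ of law $m$. Conjugation by the translation $(c,c)$ shifts all phases by $c$. Any two distinct phases may thus be assumed to be $\pm\theta$. With $a=\tau\cos\theta$ and $b=\tau\sin\theta\ne0$, we have
\begin{gather*}
g_{\pm\theta}(x)=(x_2,\,x_1+a\sin x_2\mp b\cos x_2),\\
h(x):=g_\theta^{-1}\circ g_{-\theta}(x)=(x_1+2b\cos x_2,\,x_2).
\end{gather*}
We write $F=\{0,\pi\}^2$.

\subsection{Weak mixing and invariant measures}

\begin{lem}\label{lem:wm}
The pair $\{g_\theta,g_{-\theta}\}$ satisfies {\rm(WM)}.
\end{lem}

\begin{proof}
A finite-dimensional invariant subspace is spanned by eigenfunctions of $U_h$. The operator $U_h$ multiplies the $k$-th Fourier coefficient in $x_1$ by $\ee^{-2ikb\cos x_2}$. For $k\ne0$ this multiplier takes each value on a null set. Hence every $\varphi$ in the subspace depends only on $x_2$. Then $U_{g_\theta}\varphi$ depends only on $x_1$ and also lies in the subspace, so $\varphi$ is constant.
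\end{proof}

\begin{lem}\label{lem:class}
Suppose that $m$ is not a point mass and $(\tau,m)$ is not exceptional. Let $\sigma$ be a probability measure on $\widehat{\T^2}$ invariant under $g_\beta$ for all $\beta\in\Supp m$. Then $(\tau,m)$ is resonant and, with the normalization above, $\sigma$ lies over $F$.
\end{lem}

\begin{proof}
The support $\Sigma$ of $\sigma$ is invariant under the maps $g_\beta$ and their inverses. Represent a tangent line by a vector $(v_1,v_2)$. If $v_2\ne0$, each iterate of $h$ changes $v_1/v_2$ by $-2b\sin x_2$. Poincar\'e recurrence thus gives $v_2\sin x_2=0$ on $\Sigma$. In the original coordinates, $v_2\sin(x_2-c)=0$ on $\Sigma$ for the midpoint $c$ of any two distinct phases.

Three distinct phases give two midpoints that differ modulo $\pi$, and so they force $v_2=0$ on $\Sigma$. This is impossible, because $Dg_\beta$ takes horizontal lines to vertical ones. Hence $\Supp m=\{\pm\theta\}$.

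Write an orbit in $\Sigma$ as a sequence of points $(u_{n-1},u_n)$ with vectors $(w_{n-1},w_n)$. For every choice of signs, we have $w_n\sin u_n=0$, and therefore
\[
u_{n+1}=u_{n-1}+a\sin u_n\mp b\cos u_n,\qquad w_{n+1}=w_{n-1}+a\,w_n\cos u_n .
\]
If $\sin u_0=0$ throughout $\Sigma$, then $\Sigma$ lies over $F$ and the first recursion gives $b\in\pi\Z$, as claimed. So suppose that $\sin u_0\ne0$ at some point. Then $w_0=0$, we may take $w_{-1}=w_1=1$, and $u_{-1},u_1\in\pi\Z$. In particular,
\begin{equation}\label{eq:star}
a\sin u_0\mp b\cos u_0\in\pi\Z .
\end{equation}

\emph{Case $a\ne0$.} Here $w_2=\pm a\ne0$, so $u_2=u_0\pm b$ lies in $\pi\Z$ for both signs. As $u_0\notin\pi\Z$, both $u_0$ and $b$ lie in $\pi/2+\pi\Z$. Now \eqref{eq:star} gives $a\in\pi\Z$, so $w_3=1\pm a^2\ne0$. But $u_3=u_1\pm b\notin\pi\Z$, which contradicts $w_3\sin u_3=0$.

\emph{Case $a=0$.} Here $|b|=\tau$, and for all odd $n$ we have $w_n=1$ and $u_n\in\pi\Z$. We can choose the signs so that $u_{2n}=u_0+n\tau$. The recursion then shows that $k_n=(\tau/\pi)\cos(u_0+n\tau)$ is an integer for all $n\ge0$. This sequence takes finitely many values, so $\tau/\pi$ is rational, say $i/j$ in lowest terms. Also
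\[
k_{n+1}+k_{n-1}=2k_n\cos\tau,\qquad k_0^2-2k_0k_1\cos\tau+k_1^2=(i/j)^2\sin^2\tau .
\]
Suppose $j>1$. The second identity shows that $(k_n)$ is not identically zero, and the first then gives $2\cos\tau\in\Q$. Being an algebraic integer, $2\cos\tau$ lies in $\{0,\pm1\}$, so $j=2$ or $j=3$. The left side of the second identity is now an integer, while the right side is $i^2/4$ or $i^2/12$, respectively. This contradicts $\gcd(i,j)=1$. Hence $\tau\in\pi\Z$ and $\cos\theta=0$, which is an exceptional case.
\end{proof}

\subsection{Resonant laws}\label{sub:res}
Assume now that $\Supp m=\{\pm\theta\}$ and $b\in\pi\Z$. Both maps act on $F$ by $p\mapsto p'=(p_2,p_1+b)$. With $\mathbf e_1,\mathbf e_2$ the coordinate vectors,
\begin{equation}\label{eq:taylor}
g_{\pm\theta}(p+z)=p'+A_pz\pm\frac{b\cos p_2}{2}\,z_2^2\,\mathbf e_2+O(|z|^3),\qquad A_p=\begin{pmatrix}0&1\\1&a\cos p_2\end{pmatrix}.
\end{equation}
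So the derivative on $F$ is not random.

If $b\in2\pi\Z$, then $p''=p$, and $A_{p'}A_p$ has determinant one and trace $2+a^2\cos p_1\cos p_2$. Otherwise $F$ is a single cycle of length four, along which the product has determinant one and trace $2+a^4$. It follows that \emph{$(\tau,m)$ is exceptional if and only if some cycle in $F$ is not hyperbolic.}

In the hyperbolic case, the randomness of the quadratic term in \eqref{eq:taylor} repels orbits from $F$. Below, $g$ denotes the random map $g_{\pm\theta}$.

\begin{lem}\label{lem:drift}
If $(\tau,m)$ is resonant and not exceptional, there is a continuous function $G$ on $\T^2\setminus F$ such that
\begin{itemize}
\item[(i)] $-C(1+|\log\dist(\cdot,F)|)\le G\le C$;
\item[(ii)] $r_g:=G\circ g-G$ is bounded, and $\E\,r_g\ge1$ on a punctured neighborhood of $F$.
\end{itemize}
\end{lem}

\begin{proof}
Along each cycle, choose bases with $A_pv^u_p=\pm\lambda v^u_{p'}$ and $A_pv^s_p=\pm\lambda^{-1}v^s_{p'}$, where $\lambda>1$ depends only on the cycle. For $x=p+\xi v^u_p+\zeta v^s_p$ near $p$, set $y(x)=(\xi,\zeta^2)$. By \eqref{eq:taylor},
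\begin{equation}\label{eq:B}
y(g_{\pm\theta}x)=\begin{pmatrix}\epsilon_p\lambda&\pm c_p\\0&\lambda^{-2}\end{pmatrix}y(x)+O(|y(x)|^{3/2}),
\end{equation}
with fixed signs $\epsilon_p$. The number $c_p$ is the product of $\frac12b\cos p_2$, the square of the second coordinate of $v^s_p$, and the $v^u_{p'}$-component of $\mathbf e_2=A_p\mathbf e_1$. It therefore vanishes only if $v^s_p$ is horizontal. In that case $v^s_{p'}$ is vertical, so $c_{p'}\ne0$.

Let $p^{(n)}$ be the orbit of $p$, and let $B_N$ be the product of the first $N$ random matrices in \eqref{eq:B} along it. Then
\[
B_Ny=\big(\pm\lambda^N(y_1+S_Ny_2),\ \lambda^{-2N}y_2\big),\qquad S_N=\sum_{n<N}\varsigma_n\,c_{p^{(n)}}\lambda^{-3n-1},
\]
where the $\varsigma_n$ are independent signs, each taking both values with probability at least $\min m(\{\pm\theta\})$. The sums $S_N$ converge uniformly to a bounded variable $S$. By a theorem of L\'evy \cite{Levy}, a convergent series of independent discrete variables has no atoms if the product of their largest point masses is zero. This applies to $S$.

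Hence there is $\delta>0$ such that $\P(|y_1+S_Ny_2|\le\delta)\le1/4$ for all unit vectors $y$ and all large $N$. Since $|B_Ny|\gtrsim\lambda^{-2N}$ always holds,
\[
\E\log|B_Ny|\ge\tfrac34N\log\lambda-\tfrac14\cdot2N\log\lambda-C .
\]
Fix $N$ so that the right side is at least $2$ for every $p\in F$.

Let $G_0$ be continuous on $\T^2\setminus F$ and equal to $\log|y|$ near $F$, and write $Q\chi=\E\,\chi\circ g$. By \eqref{eq:B}, the function $G_0\circ g-G_0$ is bounded, and $Q^NG_0-G_0\ge1$ near $F$. Take $G=\sum_{i=0}^{N-1}Q^iG_0$. Then $G-NG_0$ is bounded and $QG-G=Q^NG_0-G_0$, which gives (i) and (ii).
\end{proof}

\begin{prop}\label{prop:res}
If $(\tau,m)$ is resonant and not exceptional, the model is exponentially mixing.
\end{prop}

\begin{proof}
For small $t>0$, the weight $W=\ee^{-tG}$ satisfies $W\in L^2$ and $W^{-1}\in L^\infty$. Let $\Kc_t$ be the Hilbert space of Hilbert--Schmidt operators on $L^2$ whose range is orthogonal to the function $W^{-1}$. Define
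\[
\Pc_tT=\E\,U_g\,\ee^{-tr_g}\,TU_g^* .
\]
Since $(U_g\ee^{-tr_g})^*W^{-1}=W^{-1}$, the operator $\Pc_t$ preserves $\Kc_t$. We claim that $w(\Pc_t|_{\Kc_t})<1$ for all small $t$.

Otherwise there are $t_k\to0$ and $T_k\in\Kc_{t_k}$ with
\begin{equation}\label{eq:contra}
\|T_k\|_2=1,\qquad|\langle\Pc_{t_k}T_k,T_k\rangle|\ge1-t_k^2 .
\end{equation}
As $\|\Pc_t-\Pc_0\|=O(t)$, we have $|\langle\Pc_0T_k,T_k\rangle|\to1$. Expanding the square as in \eqref{eq:var} and using \eqref{eq:E}, we get $\Ec_{T_k}(g_{\pm\theta})\to0$. Moreover,
\[
\|T_k^*1\|_{L^2}=\|T_k^*(1-\ee^{t_kG})\|_{L^2}\le\|1-\ee^{t_kG}\|_{L^2}\to0.
\]
By Proposition \ref{prop:limit} and Lemmas \ref{lem:wm} and \ref{lem:class}, a subsequence of $\nu_{T_k}$ converges weakly to a measure on $F$. Lemma \ref{lem:drift}(ii) then gives $\int\E\,r_g\,\dd\nu_{T_k}\ge1/2$ for large $k$, and so
\[
\|\Pc_{t_k}T_k\|_2^2\le\E\int\ee^{-2t_kr_g}\,\dd\nu_{T_k}\le1-t_k+O(t_k^2).
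\]
This contradicts \eqref{eq:contra} and proves the claim.

Fix such a $t$. Let $\varphi,\psi$ be nonconstant Fourier modes, and let $\mathcal U_n$ be the unitary operator of an $n$-fold composition of the maps $g_{\pm\theta}$. The operator $T=\langle\cdot,\varphi\rangle W\varphi$ lies in $\Kc_t$. Since $U_g\ee^{-tr_g}W=WU_g$, we have $\Pc_t^nT=\E\,\langle\cdot,\mathcal U_n\varphi\rangle W\mathcal U_n\varphi$. By \eqref{eq:berger},
\[
\E|\langle\mathcal U_n\varphi,\psi\rangle|^2=\langle(\Pc_t^nT)\psi,W^{-1}\psi\rangle\le2\,w(\Pc_t|_{\Kc_t})^n\,\|W\|_{L^2}\|W^{-1}\|_{L^\infty}.
\]
Lemma \ref{lem:as} completes the proof.
\end{proof}

\subsection{Almost-sure exponential mixing for independent phases}

\begin{proof}[Proof of Theorem \ref{thm:iid}]
If $(\tau,m)$ is not resonant, Lemmas \ref{lem:wm} and \ref{lem:class} give (WM) and (NI) for the maps $g_\beta$. By Theorem \ref{thm:general}(a), their two-point operator has spectral radius less than one. Its square is the two-point operator of $f_\omega$. So $\gamma>0$, and the model is exponentially mixing.

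If $(\tau,m)$ is resonant, then $g_\theta$ and $g_{-\theta}$ induce the same homeomorphism of the part of $\widehat{\T^2}$ over $F$. It has an invariant probability measure, so $\gamma=0$ by Theorem \ref{thm:general}(b). If the pair is not exceptional, Proposition \ref{prop:res} gives exponential mixing.

If the pair is exceptional, there is a nonhyperbolic cycle in $F$. Along it, the derivative of every $\ell$-fold composition has norm $O(\ell)$. Lemma \ref{lem:stretch}, with $\ell$ large, rules out \eqref{eq:EM} for every sequence of phases.
\end{proof}

\section{Application to Pierrehumbert: dependent phases}\label{sec:joint}

The group generated by the maps $f_\omega$ need no longer contain a shear. We use flows instead, obtained as limits of iterates. If $\eta_k\downarrow0$ and $Y$ is a smooth vector field with flow $\phi^t$, then the convergence of Euler's method gives
\begin{equation}\label{eq:euler}
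h_k=\Id+\eta_kY+o(\eta_k)\ \text{ in }C^2\quad\Longrightarrow\quad h_k^{\lfloor t/\eta_k\rfloor}\to\phi^t\ \text{ in }C^1 .
\end{equation}
For a function $K$ on $\T^2$, let $\phi_K^t$ be the flow of $X_K=(\partial_2K,-\partial_1K)$.

\subsection{Pairs of Hamiltonian flows}

\begin{lem}\label{lem:flows}
Let $K,L$ be nonconstant real-analytic functions on $\T^2$. Let $Z$ be a closed set containing their common critical points and every nonconstant analytic arc on which both are constant.
\begin{itemize}
\item[(i)] Every probability measure on $\widehat{\T^2}$ invariant under both flows lies over $Z$.
\item[(ii)] If $Z$ has zero area and connected complement, the two flows together satisfy {\rm(WM)}.
\end{itemize}
\end{lem}

\begin{proof}
The function $K$ has finitely many critical values. Its other level sets fill finitely many annuli of closed orbits. On each, the flow has the form $\vartheta\mapsto\vartheta+t\Omega(K)$ in angle coordinates, with $\Omega$ analytic.

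The function $\Omega$ is not constant. Indeed, extend the annulus to a maximal annulus of closed orbits; each of its two ends accumulates on a zero of $X_K$. An orbit passing very close to a zero stays close to it over any bounded time. If the period were constant, each end would therefore shrink to a point, and $\T^2$ would be a sphere. So there is a countable set $C_K$, containing the critical values, outside which $\Omega'\ne0$ on every annulus. Define $C_L$ likewise, and put $J=X_KL$.

(i) Let $\sigma$ be invariant. If $x\notin Z$ and $X_K(x)\ne0$, then $t\mapsto L(\phi_K^tx)$ is analytic and nonconstant. This orbit thus meets $\{J=0\}\cup\{L\in C_L\}$ at only countably many times. By invariance and Fubini's theorem, $\sigma$-almost every such point has $J\ne0$ and $L\notin C_L$, and hence $X_L\neq0$. The same holds with $K$ and $L$ exchanged. So almost every point outside $Z$ satisfies
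\[
J\ne0,\qquad K\notin C_K,\qquad L\notin C_L .
\]
Where $K\notin C_K$, the derivative of $\phi_K^t$ in the coordinates $(\vartheta,K)$ is a nontrivial shear. Poincar\'e recurrence forces the tangent line to be $\ker\dd K$ almost everywhere on this set. Similarly, it is $\ker\dd L$ where $L\notin C_L$. These two lines differ where $J\ne0$, so $\sigma$ gives no mass to the complement of $Z$.

(ii) A finite-dimensional invariant subspace is spanned by eigenfunctions of $\phi_K^t$. The $n$-th Fourier coefficient in $\vartheta$ of an eigenfunction is supported on a level set of $n\Omega$, so it vanishes for $n\ne0$. Hence every $\varphi$ in the subspace is invariant under $\phi_K^t$, and likewise under $\phi_L^t$. It follows that $\varphi$ is locally constant on $\{J\ne0\}$. Every point outside $Z$ is carried into that set by one of the two flows. So $\varphi$ is locally constant outside $Z$, and thus constant.
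\end{proof}

\subsection{Nearby phases}
Conjugation by a translation takes a pair $f_\omega,f_{\omega'}$ to $f_0,f_\beta$, where $\beta=\omega'-\omega$. A further conjugation by $f^H_0$ takes $f_0$ to $g:=f_0^H\circ f_0^V$, and $f_0^{-1}\circ f_\beta$ to
\begin{equation}\label{eq:hbeta}
h_\beta=(f_0^V)^{-1}\circ f^V_{\beta^2}\circ f^H_{\beta^1}\circ(f_0^H)^{-1}=\Id-\tau(\beta^1\cos x_2,\ \beta^2\cos x_1)+O(|\beta|^2).
\end{equation}
Let $\beta_k\to0$ with $\beta_k\ne0$. By \eqref{eq:euler}, along a subsequence $h_{\beta_k}^{\lfloor t/|\beta_k|\rfloor}\to\phi_K^t$ for all $t$, where
\begin{equation}\label{eq:K}
K=a_1\sin x_2-a_2\sin x_1,\qquad(a_1,a_2)\ne0 .
\end{equation}

\begin{lem}\label{lem:arcs}
For $K$ as in \eqref{eq:K}, there is no nonconstant analytic arc on which both $K$ and $K\circ g$ are constant.
\end{lem}

The proof is in Appendix \ref{app:ax}.

\begin{prop}\label{prop:near}
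For $K$ as in \eqref{eq:K}, the set $\{g\}\cup\{\phi_K^t:t\in\R\}$ satisfies {\rm(WM)}. Any probability measure on $\widehat{\T^2}$ that it preserves lies over $\{\pm\pi/2\}^2$, and there is none if $\tau\notin\pi\Z$.
\end{prop}

\begin{proof}
Write $x=(u_1,u_0)$ and $g(x)=(u_3,u_2)$, so that
\begin{equation}\label{eq:rec}
u_2=u_0+\tau\sin u_1,\qquad u_3=u_1+\tau\sin u_2 .
\end{equation}
The group generated contains $g^{-1}\circ\phi_K^t\circ g$, which is the flow of $L=K\circ g$. By Lemma \ref{lem:arcs}, we can apply Lemma \ref{lem:flows} with
\[
Z=\{a_1\cos u_0=a_2\cos u_1=a_1\cos u_2=a_2\cos u_3=0\},
\]
which is a finite set by \eqref{eq:rec}. This gives (WM). It also shows that an invariant measure $\sigma$ projects to a measure whose support $Z'$ is a $g$-invariant subset of $Z$.

If $a_1a_2\ne0$, then $Z'\subset\{\pm\pi/2\}^2$. If $a_2=0$, the linearization of $\phi_K^t$ at each point of $Z$ is a nontrivial horizontal shear. So $\sigma$ charges only horizontal lines, and $Dg$ must preserve the horizontal direction on $Z'$. This means $\cos u_1=0$. If $a_1=0$, the same argument with vertical lines gives $\cos u_2=0$. In each case $Z'=g(Z')\subset\{\pm\pi/2\}^2$. Then \eqref{eq:rec} gives $\pm\tau=u_2-u_0\in\pi\Z$.
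\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:joint}(a)]
Take $\omega$ to be an accumulation point of $\Supp\mu$. After the conjugations above, the closed group generated by the support contains $g$ and a flow $\phi_K^t$. Proposition \ref{prop:near} gives (WM). It also shows that if (NI) fails, then some nonempty finite subset of $\T^2$ is invariant under $f_{\omega'}$ for all $\omega'\in\Supp\mu$. This is impossible, because $\omega'\mapsto f_{\omega'}(x)$ is finite-to-one for every $x$. Now apply Theorem \ref{thm:general}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:joint}(b)]
Let $\gamma_\beta$ be the gap of the uniform law on $\{f_0,f_\beta\}$. By concavity, $\gamma(\mu)\ge\iint\gamma_{\omega'-\omega}\,\dd\mu\,\dd\mu$. So it suffices to show that $\gamma_\beta\ge c|\beta|^2$ for small $\beta$.

Otherwise there are nonzero $\beta_k\to0$ with $\gamma_{\beta_k}=o(|\beta_k|^2)$. By \eqref{eq:var} and \eqref{eq:E}, there are $T_k$ with $\|T_k\|_2=1$, $T_k^*1=0$ and
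\[
\Ec_{T_k}(g)+\Ec_{T_k}(h_{\beta_k})=o(|\beta_k|).
\]
By \eqref{eq:E} again, $\Ec_{T_k}\big(h_{\beta_k}^{\lfloor t/|\beta_k|\rfloor}\big)\to0$ for each $t$. The group $\Gamma$ of Proposition \ref{prop:limit} therefore contains $g$ and a flow $\phi_K^t$ with $K$ as in \eqref{eq:K}. As $\tau\notin\pi\Z$, Proposition \ref{prop:near} shows that $\Gamma$ satisfies (NI) and (WM), a contradiction.
\end{proof}

\subsection{Small amplitude}

\begin{proof}[Proof of Theorem \ref{thm:joint}(c)]
The map $f_0$ fixes $(0,\pi)$, where its derivative has trace $2-\tau^2$. By Lemma \ref{lem:stretch}, point masses are not exponentially mixing for $\tau\le2$. It remains to show that all other laws have $\gamma>0$ when $\tau$ is small.

Suppose this fails along a sequence $\tau_k\to0$. Then (NI) or (WM) fails for each of the corresponding supports, and hence for any two of its points. By Theorem \ref{thm:general}(b), there are $\beta_k\ne0$ with $\gamma_{\beta_k}=0$ at amplitude $\tau_k$. We may assume that $\beta_k$ converges.

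\smallskip
\noindent{\bf Step (1). Two limiting flows.} We drop the index $k$ from $\tau$ and $\beta$, and pass to subsequences as needed. First, $f_0=\Id+\tau X_K+O(\tau^2)$, where now
\[
K=\cos x_1-\cos x_2 .
\]
If $\lim\beta\ne(\pi,\pi)$, put $\eta=\tau|\beta|$. Then $f_0^{-1}\circ f_\beta=\Id+\eta X_L+o(\eta)$, where
\[
L=\lim|\beta|^{-1}\big(\cos(x_1-\beta^2)-\cos(x_2-\beta^1)-K\big).
\]
If $\beta\to0$, this is a nonzero combination of $\sin x_1$ and $\sin x_2$. Otherwise it is still not a multiple of $K$, because that would force $\lim\beta\in\{0,(\pi,\pi)\}$.

If instead $\beta=(\pi,\pi)+\tilde\beta$ with $\tilde\beta\to0$, put $\eta=\tau|\tilde\beta|+\tau^2$. Shifting a phase by $\pi$ inverts the shear, and so
\[
f_\beta\circ f_0=\Id+\tau(\tilde\beta^1\cos x_2,\ \tilde\beta^2\cos x_1)+\tau^2(-\sin x_1\cos x_2,\ \cos x_1\sin x_2)+o(\eta).
\]
This is $\Id+\eta X_L+o(\eta)$ for a nonzero combination $L$ of $\sin x_1$, $\sin x_2$ and $\sin x_1\sin x_2$. In both cases,
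\[
L=c_0K+c_1\sin x_1+c_2\sin x_2+c_3\sin x_1\sin x_2+c_4\cos x_1,
\]
with $(c_1,\dots,c_4)\ne0$ and $c_3c_4=0$.

Since $\gamma_\beta=0$, we can choose $T_k$ with $\Ec_{T_k}(f_0)+\Ec_{T_k}(f_\beta)=o(\min\{\tau,\eta\})$. By \eqref{eq:E} and \eqref{eq:euler}, the group $\Gamma$ of Proposition \ref{prop:limit} contains both $\phi_K^t$ and $\phi_L^t$. We reach a contradiction by showing that these flows satisfy (WM) and (NI).

\smallskip
\noindent{\bf Step (2). Common level curves.} The critical set of $K$ is $F=\{0,\pi\}^2$, and $\{K=0\}$ is the union of the two diagonals $x_2=\pm x_1$. Each regular level set is a single closed curve, symmetric under $x_1\mapsto-x_1$ and under $x_2\mapsto-x_2$. If $L$ were constant on an arc of such a curve, it would be constant on the whole curve. Separating the four parities would then give $c_1=\dots=c_4=0$.

On the diagonal $x_2=\pm x_1$, the function $L$ is constant only if $c_3=c_4=0$ and $c_1=\mp c_2$. This happens on at most one diagonal. So Lemma \ref{lem:flows} applies with $Z$ the union of $F$ and at most one diagonal. The complement of $Z$ is connected, and (WM) follows.

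\smallskip
\noindent{\bf Step (3). Invariant measures.} An invariant measure lies over $Z$. On a diagonal, $\phi_K^t$ is the flow of $\dot x_1=\pm\sin x_1$, so by recurrence the measure lies over $F$. A point of $F$ carrying positive mass must be fixed by $\phi_L^t$, which forces $c_1=c_2=0$.

At that point, the Hessian of $K$ is $\pm z_1^2\pm z_2^2$, and the Hessian of $L-c_0K$ is a nonzero multiple of $z_1z_2$ or of $z_1^2$. Under the Poisson bracket these generate all quadratic forms. The two linearized flows therefore generate $SL_2(\R)$, which preserves no probability measure on the projective line. This proves (NI).
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:egorov}}\label{app:egorov}

By density, we may assume that $A$ is a classical pseudodifferential operator of order zero. We allow diffeomorphisms that do not preserve volume, and consider $U_g^{-1}AU_g$. For smooth $g$, this is again such an operator, with symbol $a\circ\tilde g$, by the change of variables formula.

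We use the commutator estimate of Calder\'on and Coifman--Meyer \cite{CM}: if $B$ is a classical pseudodifferential operator of order one and $\chi$ is Lipschitz, then $\|[B,\chi]\|_{L^2\to L^2}\le C_B\|\chi\|_{\rm Lip}$. For a fixed smooth vector field $X$,
\[
[A,\chi X]=[AX,\chi]-A\,(X\chi)+\chi[A,X].
\]
Expanding a smooth vector field $Y$ in a finite spanning family of such $X$, we obtain $\|[A,Y]\|\le C_A\|Y\|_{C^1}$.

Let $\phi$ be a smooth diffeomorphism which is $\eps$-close to the identity in $C^1$. Join it to the identity along geodesics by an isotopy $\phi_t$. The generating vector fields satisfy $\|Y_t\|_{C^1}\lesssim\eps$, and
\[
\frac{\dd}{\dd t}\,U_{\phi_t}^{-1}AU_{\phi_t}=U_{\phi_t}^{-1}[Y_t,A]U_{\phi_t}.
\]
Hence $\|U_\phi^{-1}AU_\phi-A\|\lesssim_A\eps$.

Now let $g$ be a $C^1$ diffeomorphism, and let $g_j\to g$ in $C^1$ with $g_j$ smooth. The estimate just proved, applied to $\phi=g_i\circ g_j^{-1}$, shows that $U_{g_j}^{-1}AU_{g_j}$ is Cauchy in norm. Its limit is $U_g^{-1}AU_g$, because $U_{g_j}^{\pm1}\to U_g^{\pm1}$ strongly. The symbols $a\circ\tilde g_j$ converge uniformly to $a\circ\tilde g$. This proves the first assertion. Since the approximating sequence was arbitrary, a diagonal argument gives continuity in $g$. \qed

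\section{Proof of Lemma \ref{lem:arcs}}\label{app:ax}

We use a theorem of Ax \cite[Theorem 3]{Ax}. If $y_1,\dots,y_n$, $n\ge1$, are germs of analytic functions of one variable which are linearly independent over $\Q$ modulo constants, then $\C(y_1,\dots,y_n,\ee^{y_1},\dots,\ee^{y_n})$ has transcendence degree at least $n+1$ over $\C$.

Along an arc as in the statement, $u_0,\dots,u_3$ lift to real-analytic functions, not all constant, which satisfy \eqref{eq:rec}. Both
\[
a_1\sin u_0-a_2\sin u_1\qquad\text{and}\qquad a_1\sin u_2-a_2\sin u_3
\]
are constant. If $a_2=0$, then $u_0$ and $u_2$ are constant. If $a_1=0$, then $u_1$ and $u_3$ are constant. In either case \eqref{eq:rec} makes all four functions constant, a contradiction.

If $a_1a_2\ne0$, these relations and \eqref{eq:rec} express each $\sin u_j$ as an affine function of $u_0,\dots,u_3$. So each $\ee^{iu_j}$ is algebraic over $\C(u_0,\dots,u_3)$. Let $y_1,\dots,y_n$ be a maximal subfamily of the $iu_j$ that is linearly independent over $\Q$ modulo constants. Then $n\ge1$ and $\C(u_0,\dots,u_3)=\C(y_1,\dots,y_n)$. The field in Ax's theorem thus has transcendence degree at most $n$, a contradiction. \qed

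\begin{thebibliography}{99}
\bibitem{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971).
\bibitem{Bekka} M. E. B. Bekka, \emph{Amenable unitary representations of locally compact groups}, Invent. Math. 100 (1990).
\bibitem{BG} B. Bekka and Y. Guivarc'h, \emph{A spectral gap property for random walks under unitary representations}, arXiv:math/0508195.
\bibitem{BC} A. Blumenthal and W. Cooperman, \emph{Sparse power spectrum for passive scalars under Pierrehumbert flow}, arXiv:2610.31241.
\bibitem{BCG} A. Blumenthal, M. Coti Zelati and R. S. Gvalani, \emph{Exponential mixing for random dynamical systems and an example of Pierrehumbert}, Ann. Probab. 51 (2023); arXiv:2204.13651.
\bibitem{Burger} M. Burger, \emph{Kazhdan constants for $SL(3,\Z)$}, J. Reine Angew. Math. 413 (1991).
\bibitem{CD} S. Cantat and R. Dujardin, \emph{Hyperbolicity for large automorphism groups of projective surfaces}, J. \'Ec. polytech. Math. 12 (2025).
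\bibitem{CM} R. Coifman and Y. Meyer, \emph{Commutateurs d'int\'egrales singuli\`eres et op\'erateurs multilin\'eaires}, Ann. Inst. Fourier 28 (1978).
\bibitem{Coop} W. Cooperman, \emph{Exponential mixing by shear flows}, SIAM J. Math. Anal. 55 (2023).
\bibitem{CIS} W. Cooperman, G. Iyer and S. Son, \emph{A Harris theorem for enhanced dissipation, and an example of Pierrehumbert}, arXiv:2403.19858.
\bibitem{DD1} J. DeWitt and D. Dolgopyat, \emph{Expanding on average diffeomorphisms of surfaces: exponential mixing}, arXiv:2410.08445.
\bibitem{DD2} J. DeWitt and D. Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.
\bibitem{DDZ} J. DeWitt, D. Dolgopyat and Z. Zhang, \emph{Ergodicity of (co)expanding on average random dynamical systems}, arXiv:2605.21199.
\bibitem{DKK} D. Dolgopyat, V. Kaloshin and L. Koralov, \emph{Sample path properties of the stochastic flows}, Ann. Probab. 32 (2004).
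\bibitem{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random Walks and Geometry, de Gruyter, 2004.
\bibitem{Gerard} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations 16 (1991).
\bibitem{Levy} P. L\'evy, \emph{Sur les s\'eries dont les termes sont des variables \'eventuelles ind\'ependantes}, Studia Math. 3 (1931).
\bibitem{Pearcy} C. Pearcy, \emph{An elementary proof of the power inequality for the numerical radius}, Michigan Math. J. 13 (1966).
\bibitem{P} R. T. Pierrehumbert, \emph{Tracer microstructure in the large-eddy dominated regime}, Chaos Solitons Fractals 4 (1994).
\bibitem{Seeley} R. T. Seeley, \emph{Integro-differential operators on vector bundles}, Trans. Amer. Math. Soc. 117 (1965).
\bibitem{Son} S. Son, \emph{Quantitative dependence of the Pierrehumbert flow's mixing rate on the amplitude}, arXiv:2510.27686.
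\bibitem{Tartar} L. Tartar, \emph{H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).
\bibitem{Zhang} W. Zhang, \emph{Exponential mixing for Hamiltonian shear flow}, arXiv:2502.09123.
\end{thebibliography}

\end{document}
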